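\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathscr K}
\newcommand{\F}{\mathscr F}
\newcommand{\ii}{\mathrm i}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large Everywhere regularity for elasticity type systems\\ with $p$-growth in dimension three}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that in dimension three the local minimizers of the symmetrized $p$-Dirichlet energy have a H\"older continuous gradient at every interior point if $\frac43\le p\le\frac{10}3$, in the degenerate as well as in the non-degenerate case. For these exponents the singular set allowed by the partial regularity theory is therefore empty. The same holds for every isotropic elasticity tensor on an explicit interval of exponents, which contains $[\frac32,3]$ for Poisson ratios up to $0.31$. In dimension $n$ it holds for the symmetrized $p$-Dirichlet energy if $|p-2|\le n^{-1/2}$.
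\end{abstract}

\section{Introduction}

The subject of this paper is the interior regularity of local minimizers $u\in W^{1,p}(\Omega;\R^n)$ of
\begin{equation}\label{e:F}
\F_{\mu,\kappa}(u)=\int_\Omega\frac1p\Big(\big(\mu+\langle\C e(u),e(u)\rangle\big)^{p/2}-\mu^{p/2}\Big)dx+\kappa\int_\Omega|u-g|^p\,dx .
\end{equation}
Here $e(u)=(\nabla u+\nabla u^T)/2$ is the strain, $\C$ is an isotropic elasticity tensor, and $\mu,\kappa\ge0$. We prove that in dimension three minimizers have no singular points, for a wide range of exponents on both sides of $2$.

Such energies form the bulk part of Griffith's fracture model for nonlinear materials. The sub-quadratic exponents $p=1+1/N$ describe power-law hardening with exponent $N$, see \cite{Hut}. To pass from weak to strong minimizers by the method of De~Giorgi, Carriero and Leaci \cite{DCL}, one has to know that the displacement is of class $C^1$ away from the crack, see \cite{CFI17,CCI}.

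For $\kappa=0$ and $\C=\mathrm{Id}$ the equilibrium equation is the symmetrized $p$-Laplace system
\begin{equation}\label{e:sys}
\dv\big((\mu+|e(u)|^2)^{p/2-1}e(u)\big)=0 .
\end{equation}
With $\nabla u$ in place of $e(u)$, solutions are of class $C^{1,\alpha}$ by the theorem of Uhlenbeck \cite{Uhl} and its sub-quadratic version \cite{AF}. Those proofs use that the energy density is a subsolution of a scalar equation, and they do not carry over to \eqref{e:sys}, see \cite{BK}. It is known that $(\mu+|e(u)|^2)^{(p-2)/4}e(u)$ has a square integrable gradient; see \cite{BR,BD,GP} for global and non-autonomous versions. In the plane this leads to full regularity \cite{DKS,CFI}. For $n\ge3$ and $\mu>0$, Conti, Focardi and Iurlano \cite{CFI} proved regularity outside a closed set, whose dimension is less than $n-2$ in the autonomous case. They single out as a major open problem whether this set can be non-empty. Full regularity has been obtained by Beir\~ao da Veiga \cite{BdV} when $p$ is so close to $2$ that the nonlinearity can be absorbed by means of a Calder\'on--Zygmund constant. The same approach is used for the full gradient in \cite{BC}.

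We prove that for
\[
n=3,\qquad \C=\mathrm{Id},\qquad \tfrac43\le p\le\tfrac{10}3,\qquad \mu\ge0,\qquad\kappa\ge0,\qquad g\in L^\infty,
\]
every local minimizer has a locally H\"older continuous gradient (Theorems~\ref{t:aut} and \ref{t:nonaut}). This includes the pure power law $\mu=0$, for which \cite{CFI} gives no partial regularity statement. In the autonomous case we also obtain $u\in W^{2,2}_\loc$ and a scale invariant estimate of the same form as for linear systems. The theorems cover every isotropic tensor in dimension three, and the identity tensor in every dimension, on the intervals of exponents listed in Section~\ref{s:hyp}. They do not settle the problem for all $p$. The remaining exponents and anisotropic tensors are not treated, and we do not claim that the endpoints are sharp.

In non-divergence form, the system says that $\nabla e(u)$ lies in a fixed cone. We construct a quadratic form that is non-negative on this cone, but whose integral against the Newtonian kernel is negative on all compactly supported fields. The scheme of combining an algebraic condition with an integral inequality for the weight $|x|^{2-n}$ is due to Cordes \cite{Cor}, and it was developed for systems by Koshelev \cite{Kos}. Cordes' condition was applied to $p$-harmonic functions in \cite{MW}, and a weighted positivity property of the three-dimensional Lam\'e operator is proved in \cite{LM}. Our contribution is the construction of the forms for the strain gradient. To reach $p=\frac43$ we use a form which involves, besides $\dv e(u)$, the gradients of the dilatation and of the rotation.

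Section~\ref{s:prel} contains the assumptions and the statement of the weighted inequality. In Section~\ref{s:basic} we prove the pointwise inequalities and deduce Caccioppoli and decay estimates. Section~\ref{s:full} establishes full regularity, first for $\kappa=0$ and then in general. The weighted inequality is proved in Appendix~\ref{a:tech}.

\section{Preliminaries}\label{s:prel}

Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge3$, and $m:=n-2$. A local minimizer is a map whose energy cannot be lowered by changing it on a compact subset of $\Omega$. We write $[\,\cdot\,]_{\alpha,B}$ for the H\"older seminorm on $B$. The letter $c$ denotes positive constants that may change from line to line.

\subsection{Assumptions on the integrand}\label{s:hyp}

Up to a factor, which can be absorbed in $\mu$ and $\kappa$, an isotropic tensor has the form
\[
\C\xi=\xi+\ell\,(\operatorname{tr}\xi)\,\mathrm{Id},\qquad \ell>-1/n .
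\]
On symmetric matrices we set $\langle\xi,\eta\rangle_\C:=\langle\C\xi,\eta\rangle$, with norm $|\cdot|_\C$, and
$f_\mu(\xi):=\frac1p\big((\mu+|\xi|_\C^2)^{p/2}-\mu^{p/2}\big)$. We always assume that one of the following conditions holds:
\begin{itemize}
\item[(Exp1)] $n=3$, $\ell=0$ and $\frac43\le p\le\frac{10}3$;
\item[(Exp2)] $n=3$ and $\big(1-\frac2p\big)^2\le\frac{6}{19(2+\ell)}$;
\item[(Exp3)] $n\ge3$, $\ell=0$ and $|p-2|\le n^{-1/2}$.
\end{itemize}
For $n=3$ the Poisson ratio is $\nu=\ell/(1+2\ell)$. Thus (Exp2) holds for all $p\in[\frac32,3]$ if $\nu\le\frac{16}{51}$.

The function $f_\mu$ is strictly convex and satisfies $c^{-1}|\xi|^p-c\le f_\mu(\xi)\le c(1+|\xi|^p)$ and
\begin{equation}\label{e:mon}
\langle\nabla f_\mu(\xi)-\nabla f_\mu(\eta),\xi-\eta\rangle\ge c^{-1}(\mu+|\xi|^2+|\eta|^2)^{p/2-1}|\xi-\eta|^2 ,
\end{equation}
see \cite[Section~2]{CFI}.

\subsection{The gradient of the strain}

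We consider tensors $T=(T_{ijk})$ with $T_{ijk}=T_{jik}$, and denote by $T_k$ the symmetric matrix $(T_{ijk})_{i,j}$. To $T$ we associate
\[
Y_i:=\sum_jT_{ijj},\qquad Z_k:=\sum_iT_{iik},\qquad W:=2(Y-Z),\qquad \Theta_{ijk}:=2(T_{ikj}-T_{jki}),
\]
with the convention $|\Theta|^2:=\sum_{i<j}\sum_k\Theta_{ijk}^2$. For a vector field $v$ let $T(v)_{ijk}:=\partial_ke_{ij}(v)$. In this case
\[
Y=\dv e(v),\qquad Z=\nabla\dv v,\qquad W=\Delta v-Z,\qquad \Theta_{ijk}=\partial_k(\partial_jv_i-\partial_iv_j).
\]
Splitting $\nabla\partial_kv$ into its symmetric and skew parts gives
\begin{equation}\label{e:T}
|T(v)|^2=|\nabla^2v|^2-\tfrac12|\Theta|^2,\qquad |\Theta|^2=|\nabla^2v|^2-\sum_k\operatorname{tr}\big((\nabla\partial_kv)^2\big).
\end{equation}
Since $\partial_j\partial_kv_i=T_{ijk}+T_{ikj}-T_{jki}$, we also have $|\nabla^2v|\le3|T(v)|$.

\subsection{A weighted inequality}

For $q\in\R^4$ we define
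\[
\Q_q(T):=|T|^2-q_1|Z|^2-2q_2\langle Z,W\rangle-q_3|W|^2-q_4\big(|\Theta|^2-|W|^2\big).
\]
For integers $j\ge1$ let $\lambda_j:=j(j+m)$, and consider the following quadratic forms in two variables $(t,\omega)$:
\begin{gather*}
G_j:=\omega^2+\frac{(t+n\omega)^2}{\lambda_j-2n}\quad(j\ne2),\qquad G_2:=\frac2{n+2}\Big(\frac{t^2}{2n}+\omega^2\Big),\\
F_j:=(q_1-1)t^2+2m(q_2-1)t\omega+\big((q_3-\tfrac12)\lambda_j+(q_3-q_4-1)m^2\big)\omega^2-mG_j .
\end{gather*}
We call $q$ \emph{admissible} if $q_1>1$, $q_3>\frac12$, $0\le q_4<\frac12$, and $F_1,F_2,F_3$ are positive definite. In that case all the $F_j$ are positive definite, because $F_j\ge F_3$ for $j\ge3$.

The next two results are proved in Appendix~\ref{a:tech}. We set $\rho_\varepsilon(x):=(|x|\vee\varepsilon)^{2-n}$.

\begin{proposition}\label{p:weight}
Let $q$ be admissible. There is $\delta=\delta(n,q)>0$ such that, for every $\varepsilon>0$ and every $v\in W^{2,2}(\R^n;\R^n)$ with compact support,
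\[
\int_{\R^n}\Q_q(T(v))\,\rho_\varepsilon\,dx\le-\delta\int_{\R^n}|T(v)|^2\rho_\varepsilon\,dx .
\]
\end{proposition}

\begin{lemma}\label{l:forms}
Each of the following forms equals $\Q_q$ for an admissible $q$:
\begin{align*}
\Q'&:=|T|^2-n|Y|^2&&(n\ge3),\\
\Q''&:=|T|^2+\ell|Z|^2-\tfrac{19}6|Y+\ell Z|^2&&(n=3,\ \ell>-\tfrac13),\\
\Q'''&:=|T|^2-\tfrac1{14}\big(|\Theta|^2-\tfrac12|W|^2\big)-\tfrac1{13}\big(37|Y|^2-6\langle Y,Z\rangle+2|Z|^2\big)&&(n=3).
\end{align*}
\end{lemma}

\section{Basic regularity results}\label{s:basic}

Let $\K$ be the cone of all tensors $T$ for which there is a symmetric matrix $E$ with $|E|_\C\le1$ and
\begin{equation}\label{e:cone}
Y_i+\ell Z_i+(p-2)\sum_k(\C E)_{ik}\langle E,T_k\rangle_\C=0,\qquad i=1,\dots,n .
\end{equation}
If $\kappa=0$, a formal expansion of the equilibrium system gives \eqref{e:cone} for $T=T(u)$, with $E=e(u)(\mu+|e(u)|^2_\C)^{-1/2}$. The estimates in this section use only the inclusion $T(u)\in\K$, and require no regularity of $E$.

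\subsection{Pointwise inequalities}

\begin{lemma}\label{l:point}
One of the forms in Lemma~\ref{l:forms} is non-negative on $\K$.
\end{lemma}

\begin{proof}
Let $T\in\K$ and $\gamma:=p-2$. Under (Exp3), equation \eqref{e:cone} gives $|Y|\le|\gamma||T|$, so that $\Q'(T)\ge0$. From now on $n=3$.

The forms and the cone are invariant under rotations, so we may assume that $E$ is diagonal. Fix an index $k$, call $i,j$ the other two, and put
\[
t:=T_{kkk},\quad a_1:=T_{iik},\quad a_2:=T_{jjk},\quad b_1:=T_{kii},\quad b_2:=T_{kjj},\quad N_k:=t^2+a_1^2+a_2^2+2b_1^2+2b_2^2 .
\]
Then $Y_k=t+b_1+b_2$, $Z_k=t+a_1+a_2$, and
\[
|T|^2=N_0+N_1+N_2+N_3,\qquad N_0:=2(T_{123}^2+T_{231}^2+T_{312}^2).
\]
Let $D$ be the diagonal part of $T_k$, and let $P$ be the matrix whose only non-zero entry is $P_{kk}=1$. We have $|P|^2_\C=1+\ell$, $\langle P,D\rangle_\C=t+\ell Z_k$ and $|D|_\C^2=t^2+a_1^2+a_2^2+\ell Z_k^2$. The $k$-th equation in \eqref{e:cone} reads
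\[
Y_k+\ell Z_k=-\gamma\langle E,P\rangle_\C\langle E,D\rangle_\C .
\]
The map $\xi\mapsto2\langle E,\xi\rangle_\C E-\xi$ has norm at most one with respect to $|\cdot|_\C$. Hence
\begin{equation}\label{e:key}
\big|2(Y_k+\ell Z_k)+\gamma(t+\ell Z_k)\big|\le|\gamma|\sqrt{1+\ell}\,|D|_\C .
\end{equation}

\smallskip\noindent\emph{The case (Exp2), and (Exp1) with $p\ge2$.}
Adding $\gamma(b_1+b_2)$ to the quantity estimated in \eqref{e:key} gives $p(Y_k+\ell Z_k)$. By the Cauchy--Schwarz inequality,
\[
p^2(Y_k+\ell Z_k)^2\le\gamma^2(2+\ell)\big(|D|_\C^2+(b_1+b_2)^2\big)\le\gamma^2(2+\ell)(N_k+\ell Z_k^2).
\]
Summing over $k$, we find
\[
|Y+\ell Z|^2\le\big(1-\tfrac2p\big)^2(2+\ell)\big(|T|^2+\ell|Z|^2\big).
\]
Under (Exp2) this gives $\Q''(T)\ge0$. If $\ell=0$ and $2\le p\le\frac{10}3$, it gives $|Y|^2\le\frac8{25}|T|^2$, and so $\Q'(T)\ge0$.

\smallskip\noindent\emph{The case (Exp1) with $p<2$.}
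Multiplying $E$ by $(3(2-p)/2)^{1/2}\le1$, we may assume that $\gamma=-\frac23$. Squaring \eqref{e:key} we obtain $6Y_k^2-4Y_kt\le\frac23(a_1^2+a_2^2)$. Therefore
\begin{align*}
N_k&\ge t^2+\tfrac13(a_1^2+a_2^2)+2(b_1^2+b_2^2)+6Y_k^2-4Y_kt\\
&=\Big(t^2+\tfrac16(Z_k-t)^2+(Y_k-t)^2+6Y_k^2-4Y_kt\Big)+\Big(\tfrac16(a_1-a_2)^2+(b_1-b_2)^2\Big).
\end{align*}
The first bracket equals
\[
\tfrac{13}6\Big(t-\tfrac{18Y_k+Z_k}{13}\Big)^2+\tfrac1{13}\big(37Y_k^2-6Y_kZ_k+2Z_k^2\big).
\]
The second one is at least $\frac17(a_1-a_2-b_1+b_2)^2$. Since $\Theta_{iki}=2(a_1-b_1)$, $\Theta_{jkj}=2(a_2-b_2)$ and $W_k=2(b_1+b_2-a_1-a_2)$, we have
\[
\tfrac17(a_1-a_2-b_1+b_2)^2=\tfrac1{14}\big(\Theta_{iki}^2+\Theta_{jkj}^2-\tfrac12W_k^2\big).
\]
The remaining three entries of $\Theta$ are twice the pairwise differences of $T_{123},T_{231},T_{312}$, so the sum of their squares is at most $6N_0$. Summing over $k$ we conclude that $\Q'''(T)\ge0$.
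\end{proof}

\subsection{Caccioppoli's inequality}

In the rest of this section the constants depend only on $n$ and $\ell$.

\begin{proposition}\label{p:cacc}
Let $u\in W^{2,2}(B_{2R};\R^n)$ satisfy $T(u)\in\K$ a.e. Then, for every $\varepsilon>0$ and every affine map $L$,
\begin{equation}\label{e:cacc}
\int_{B_R}|\nabla^2u|^2\rho_\varepsilon\,dx\le\frac c{R^n}\int_{B_{2R}\setminus B_R}\Big(|\nabla(u-L)|^2+\frac{|u-L|^2}{R^2}\Big)dx .
\end{equation}
\end{proposition}

\begin{proof}
Take $\zeta\in C_c^\infty(B_{2R})$ with $\zeta=1$ on $B_R$ and $R|\nabla\zeta|+R^2|\nabla^2\zeta|\le c$, and let $v:=\zeta(u-L)$. Then $T(v)=\zeta T(u)+U$, where $U$ vanishes outside $B_{2R}\setminus B_R$ and
\[
|U|\le cR^{-1}|\nabla(u-L)|+cR^{-2}|u-L| .
\]
Let $\Q$ be the form given by Lemma~\ref{l:point}. From $\Q(T(v)-U)=\zeta^2\Q(T(u))\ge0$ we get $-\Q(T(v))\le c|U|(|T(v)|+|U|)$. Proposition~\ref{p:weight} and Young's inequality yield
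\[
\int|T(v)|^2\rho_\varepsilon\,dx\le c\int|U|^2\rho_\varepsilon\,dx .
\]
Finally, $\rho_\varepsilon\le R^{2-n}$ outside $B_R$, and $|\nabla^2u|\le3|T(v)|$ in $B_R$.
\end{proof}

\subsection{Decay estimates}

\begin{proposition}\label{p:decay}
There are $\alpha\in(0,1)$ and $c>0$ with the following property. If $u\in W^{2,2}_\loc(\Omega;\R^n)$ and $T(u)\in\K$ a.e., then $u\in C^{1,\alpha}_\loc(\Omega;\R^n)$. Moreover, for every $B_R(x_0)\subset\subset\Omega$ and every $A\in\R^{n\times n}$,
\begin{equation}\label{e:est}
\sup_{B_{R/2}(x_0)}|\nabla u-A|+R^\alpha[\nabla u]_{\alpha,B_{R/2}(x_0)}\le c\fint_{B_R(x_0)}|\nabla u-A|\,dx .
\end{equation}
\end{proposition}

\begin{proof}
We use Widman's hole-filling argument \cite{Wid}. Let $B_{2R}(y)\subset\subset\Omega$, and translate so that $y=0$. Fix $r\in(0,R]$ and set $\Phi(s):=\int_{B_s}|\nabla^2u|^2\rho_r\,dx$.

For $r\le s\le R$ we have $\rho_r\ge(2s)^{2-n}$ on $B_{2s}\setminus B_s$. We apply \eqref{e:cacc} with radius $s$, choosing $L$ so that $u-L$ and its gradient have mean zero on this annulus. Two applications of Poincar\'e's inequality give $\Phi(s)\le c_1(\Phi(2s)-\Phi(s))$, with $c_1\ge1$. Thus $\Phi(s)\le4^{-\alpha}\Phi(2s)$, where $4^{-\alpha}:=c_1/(1+c_1)$. We iterate from $s=r$, and then use \eqref{e:cacc} with radius $R$ and $\nabla L=A$, together with Poincar\'e's inequality on $B_{2R}$. The result is
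\begin{equation}\label{e:morrey}
r^{2-n}\int_{B_r(y)}|\nabla^2u|^2dx=\Phi(r)\le c\Big(\frac rR\Big)^{2\alpha}\Phi(R)\le c\Big(\frac rR\Big)^{2\alpha}\fint_{B_{2R}(y)}|\nabla u-A|^2dx .
\end{equation}
By Poincar\'e's inequality and Campanato's theorem, $u\in C^{1,\alpha}_\loc$, and \eqref{e:est} holds with the quadratic mean of $|\nabla u-A|$ on the right.

To lower the exponent, let $M(s):=\sup_{B_s(x_0)}|\nabla u-A|$. For $0<s<s'\le R$, the estimate just proved, used on balls of radius $s'-s$, gives
\[
M(s)\le c(s'-s)^{-n/2}\|\nabla u-A\|_{L^2(B_{s'}(x_0))}\le\tfrac12M(s')+c(s'-s)^{-n}\|\nabla u-A\|_{L^1(B_R(x_0))}.
\]
By \cite[Lemma~6.1]{Giu}, $M(3R/4)$ is bounded by the right-hand side of \eqref{e:est}. The bound on the seminorm follows by using the quadratic estimate on balls of radius $R/4$ centered in $B_{R/2}(x_0)$.
\end{proof}

\section{Full regularity results}\label{s:full}

\subsection{The autonomous case}

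Minimizers are not known a priori to belong to $W^{2,2}_\loc$. We therefore approximate $f_\mu$ by integrands with quadratic growth that lead to the same cone $\K$.

\begin{theorem}\label{t:aut}
Assume one of (Exp1)--(Exp3), let $\mu\ge0$, and let $u\in W^{1,p}(\Omega;\R^n)$ be a local minimizer of $\F_{\mu,0}$.

Then $u\in C^{1,\alpha}_\loc\cap W^{2,2}_\loc(\Omega;\R^n)$, and \eqref{e:est} holds for all balls $B_R(x_0)\subseteq\Omega$. The constants $\alpha$ and $c$ depend only on $n$ and $\ell$. If $\mu>0$, then $u\in C^\infty(\Omega;\R^n)$.
\end{theorem}

\begin{proof}
\noindent{\bf Step 1.} For integers $k\ge2$ let
\[
a_k(s):=\Big(\mu+\big((s\vee\tfrac1k)\wedge k\big)^2\Big)^{p/2-1},\qquad f^k(\xi):=\int_0^{|\xi|_\C}a_k(s)\,s\,ds .
\]
Then $f^k\to f_\mu$ locally uniformly, and $f^k(\xi)\ge c^{-1}|\xi|^{p\wedge2}-c$ with $c$ independent of $k$. The function $a_k$ lies between two positive constants, and $sa_k'(s)/a_k(s)$ lies between $0$ and $p-2>-1$. Hence $\nabla f^k(\xi)=a_k(|\xi|_\C)\C\xi$ is Lipschitz continuous and strongly monotone.

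Let $w\in W^{1,2}$ be a local minimizer of $\int f^k(e(w))\,dx$. The method of difference quotients and Korn's inequality show that $w\in W^{2,2}_\loc$. We may thus apply the chain rule to the equation $\dv(a_k(|e(w)|_\C)\C e(w))=0$. Dividing by $a_k$, we obtain \eqref{e:cone} for $T(w)$ a.e., with
\[
E=\chi_{\{1/k<|e(w)|_\C<k\}}\frac{e(w)}{(\mu+|e(w)|_\C^2)^{1/2}} .
\]
So $w$ satisfies \eqref{e:est} and \eqref{e:morrey}, with constants independent of $k$.

\smallskip\noindent{\bf Step 2.} Fix a ball $B\subset\subset\Omega$ and maps $u_h\in C^\infty(\overline B;\R^n)$ with $u_h\to u$ in $W^{1,p}(B;\R^n)$. Choose $k_h\to\infty$ so that
\[
\int_Bf^{k_h}(e(u_h))\,dx\le\int_Bf_\mu(e(u_h))\,dx+\frac1h .
\]
Let $w_h$ minimize $\int_Bf^{k_h}(e(\cdot))\,dx$ on $u_h+W^{1,2}_0(B;\R^n)$. By Korn's inequality, $(w_h)_h$ is bounded in $W^{1,p\wedge2}(B;\R^n)$. By Step~1 it is also bounded in $C^{1,\alpha}$ and in $W^{2,2}$ on compact subsets of $B$. A subsequence therefore converges in $C^1_\loc(B;\R^n)$ to a map $w\in u+W_0^{1,p\wedge2}(B;\R^n)$, which belongs to $W^{2,2}_\loc$ and satisfies \eqref{e:est} on balls compactly contained in $B$. Fatou's lemma gives
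\[
\int_Bf_\mu(e(w))\,dx\le\int_Bf_\mu(e(u))\,dx .
\]
In particular $e(w-u)\in L^p$. Korn's inequality, applied to mollifications of the extension of $w-u$ by zero, shows that $w-u\in W^{1,p}_0(B;\R^n)$. By the minimality of $u$ and the strict convexity of $f_\mu$ we get $e(w)=e(u)$, and hence $w=u$. Estimate \eqref{e:est} extends to all balls contained in $\Omega$ by letting the radius increase.

If $\mu>0$, the first derivatives of $u$ solve a linear system with the H\"older continuous coefficients $\nabla^2f_\mu(e(u))$, which satisfy the Legendre--Hadamard condition. Schauder's theory then gives smoothness.
\end{proof}

\subsection{The non-autonomous case}

We use the following iteration lemma \cite[Lemma~5.13]{GM}. Let $0<b<a$, and let $\phi\ge0$ be non-decreasing with
\[
\phi(r)\le C_1\big((r/R)^a+\varepsilon\big)\phi(R)+C_2R^b\qquad\text{for }0<r\le R\le R_0 .
\]
If $\varepsilon\le\varepsilon_0(C_1,a,b)$, then $\phi(r)\le c\,(R_0^{-b}\phi(R_0)+C_2)\,r^b$ for $r\le R_0$, with $c=c(C_1,a,b)$.

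\begin{theorem}\label{t:nonaut}
Assume one of (Exp1)--(Exp3), and let $\mu,\kappa\ge0$ and $g\in L^\infty(\Omega;\R^n)$. Let $u\in W^{1,p}(\Omega;\R^n)$ be a local minimizer of $\F_{\mu,\kappa}$.

Then $u\in C^{1,\beta}_\loc(\Omega;\R^n)$ for all $0<\beta<\alpha\wedge\frac1{p-1}$, where $\alpha$ is the exponent in Theorem~\ref{t:aut}.
\end{theorem}

\begin{proof}
Here the constants may depend on $n,\ell,p,\mu,\kappa$ and $\|g\|_{L^\infty}$. Let $B_R=B_R(x_0)\subset\subset\Omega$ with $R\le1$, and set
\[
I(R):=\int_{B_R}(1+|u|^p+|\nabla u|^p)\,dx .
\]
Let $w$ minimize $\int_{B_R}f_\mu(e(\cdot))\,dx$ on $u+W^{1,p}_0(B_R;\R^n)$. All norms below are taken in $L^p(B_R)$.

\smallskip\noindent{\bf Step 1.} We test the equations for $u$ and $w$ with $u-w$ and subtract. By \eqref{e:mon} and the inequalities of H\"older, Poincar\'e and Korn,
\[
J:=\int_{B_R}(\mu+|e(u)|^2+|e(w)|^2)^{p/2-1}|e(u-w)|^2dx\le cR\,I(R)^{1-1/p}\|e(u-w)\| .
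\]
If $p\ge2$, then $\|e(u-w)\|^p\le cJ$. If $p<2$, the minimality of $w$ gives $\|e(w)\|^p\le cI(R)$, so H\"older's inequality yields $\|e(u-w)\|^2\le cJ\,I(R)^{2/p-1}$. In both cases, with $\sigma:=p\wedge\frac p{p-1}$,
\begin{equation}\label{e:comp}
\|u-w\|^p+\|\nabla(u-w)\|^p\le c\|e(u-w)\|^p\le cR^\sigma I(R).
\end{equation}

\smallskip\noindent{\bf Step 2.} Theorem~\ref{t:aut} with $A=0$, together with \eqref{e:comp}, gives $|w|^p+|\nabla w|^p\le cR^{-n}I(R)$ in $B_{R/2}$. Using \eqref{e:comp} again,
\[
I(r)\le c\big((r/R)^n+R^\sigma\big)I(R)\qquad\text{for }0<r\le R .
\]
By the iteration lemma, for every $\eta>0$ we have $I(r)\le c_\eta r^{n-\eta}$ for small $r$, locally uniformly in $x_0$.

\smallskip\noindent{\bf Step 3.} Let $\Psi(r):=\min_A\int_{B_r}|\nabla u-A|^pdx$. From the bound on $[\nabla w]_\alpha$ in \eqref{e:est}, from \eqref{e:comp} and from Step~2 we deduce, for small $R$,
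\[
\Psi(r)\le c\,(r/R)^{n+p\alpha}\,\Psi(R)+c_\eta R^{n+\sigma-\eta}\qquad\text{for }0<r\le R .
\]
We have $p\beta<p\alpha\wedge\sigma$, so we may take $\eta=\sigma-p\beta$. The iteration lemma gives $\Psi(r)\le cr^{n+p\beta}$, locally uniformly in $x_0$. Campanato's theorem concludes the proof.
\end{proof}

\begin{remark}
Theorem~\ref{t:nonaut} applies in $\Omega\setminus\Gamma$ for any closed set $\Gamma$. Consequently, for the exponents considered here, a weak minimizer of Griffith's energy with bulk term \eqref{e:F} is of class $C^1$ outside the closure of its jump set. No singular set has to be added to the crack, and $\mu=0$ is allowed.
\end{remark}

\appendix
\section{Technical results}\label{a:tech}

We write $r=|x|$ and $\hat x=x/r$.

\begin{proof}[Proof of Proposition~\ref{p:weight}]
\noindent{\bf Step 1.} \emph{Reduction to homogeneous fields.}
For small $\delta>0$ the vector $q/(1+\delta)$ is still admissible, and $\Q_q+\delta|T|^2=(1+\delta)\Q_{q/(1+\delta)}$. It is therefore enough to prove the inequality with $\delta=0$. Since $\rho_\varepsilon$ is bounded, we may assume that $v$ is smooth. By Newton's theorem, $\rho_\varepsilon(x)$ is the mean of $|x-y|^{2-n}$ over $|y|=\varepsilon$. After a translation, it thus suffices to show that
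\begin{equation}\label{e:goal}
\int_{\R^n}\Q_q(T(v))\,r^{2-n}dx\le0\qquad\text{for all }v\in C_c^\infty(\R^n;\R^n).
\end{equation}
We may also assume that $v$ vanishes near the origin. Indeed, let $\chi\in C^\infty_c(\R)$ equal $1$ near $0$, and set $\chi_k:=\chi(k^{-1}\log r)$ and $v_k:=\chi_k\,(v-v(0))$. Then $|\nabla^2v_k-\chi_k\nabla^2v|\le c/(kr)$, and this difference is supported in $\{|\log r|\le ck\}$. Hence $\nabla^2v_k\to\nabla^2v$ in $L^2(r^{2-n}dx)$.

We now take the Fourier transform of $v/r$ in the variable $\log r$. By Plancherel's theorem, \eqref{e:goal} follows once we show that
\begin{equation}\label{e:goal2}
[\Q_q(T(v))]\le0\qquad\text{for }v=r^{1+\ii\xi}h(\hat x),\quad\xi\in\R,
\end{equation}
where $h$ is smooth and complex valued. Here $[\,\cdot\,]$ denotes the integral over the unit sphere, and all quadratic forms are extended as Hermitian forms. By \eqref{e:T} and $\Delta v=Z+W$,
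\begin{equation}\label{e:split}
\begin{split}
\Q_q(T(v))={}&\big(|\nabla^2v|^2-|\Delta v|^2\big)-(\tfrac12+q_4)\big(|\Theta|^2-|W|^2\big)\\
&-(q_1-1)|Z|^2-2(q_2-1)\langle Z,W\rangle-(q_3-\tfrac12)|W|^2 .
\end{split}
\end{equation}

\smallskip\noindent{\bf Step 2.} \emph{Two identities.}
For a real function $\phi$ and a real divergence-free field $\psi$,
\[
|\nabla^2\phi|^2-|\Delta\phi|^2=\Delta|\nabla\phi|^2-\sum_{i,k}\partial_i\partial_k(\partial_i\phi\,\partial_k\phi),\qquad
\operatorname{tr}\big((\nabla\psi)^2\big)=\sum_{i,k}\partial_i\partial_k(\psi_i\psi_k).
\]
We apply these to the real and imaginary parts of the components of $v$, and of a divergence-free field $\psi$ that is homogeneous of degree $\ii\xi$. We add the results, multiply by $r^{2-n}$, and integrate by parts twice in $\{1<r<2\}$. The boundary terms cancel by homogeneity. Since $\nabla^2r^{2-n}=mr^{-n}(n\,\hat x\otimes\hat x-\mathrm{Id})$, we obtain
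\begin{equation}\label{e:ids}
\big[|\nabla^2v|^2-|\Delta v|^2\big]=m\big[|\nabla v|^2-n|\partial_rv|^2\big],\qquad
\big[\operatorname{tr}(\nabla\psi\overline{\nabla\psi})\big]=m\big[n|\psi\cdot\hat x|^2-|\psi|^2\big].
\end{equation}
In particular, if the components of $h$ are spherical harmonics of degree $l\ge0$, then
\begin{equation}\label{e:deg}
\big[|\nabla^2v|^2-|\Delta v|^2\big]=m\big(l(l+m)-(n-1)(1+\xi^2)\big)\,[|h|^2].
\end{equation}

\smallskip\noindent{\bf Step 3.} \emph{Vector spherical harmonics.}
Let $S$ run through a real orthonormal basis of spherical harmonics. If $S$ has degree $j\ge1$, write $\lambda=\lambda_j$ and set
\[
\mathsf P:=S\hat x,\qquad\mathsf B:=\lambda^{-1/2}\nabla_{S^{n-1}}S,\qquad
\mathsf c:=\sqrt{\tfrac j{2j+m}},\qquad\mathsf s:=\sqrt{\tfrac{j+m}{2j+m}},
\]
\[
\mathsf H_-:=\mathsf c\,\mathsf P+\mathsf s\,\mathsf B,\qquad\mathsf H_+:=\mathsf s\,\mathsf P-\mathsf c\,\mathsf B .
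\]
For $j=0$ there is only $\mathsf H_+:=\mathsf P$. The fields $\mathsf H_-$ and $\mathsf H_+$ are multiples of the restrictions of $\nabla(r^jS)$ and $\nabla(r^{-j-m}S)$ to the sphere. Their components are therefore spherical harmonics of degree $j-1$ and $j+1$, respectively.

We complete the $\mathsf H_\pm$ to an orthonormal basis of $L^2(S^{n-1};\R^n)$ by fields $\mathsf C$, each having components of a single degree, which is necessarily at least $1$. These fields are orthogonal to all $\mathsf P$ and $\mathsf B$, hence tangential and divergence-free. All the fields are extended to $\R^n\setminus\{0\}$ as $0$-homogeneous maps.

A \emph{mode} is either a multiple of one $\mathsf C$, or a combination of the $\mathsf H_\pm$ belonging to one $S$. Distinct modes are orthogonal for each term of \eqref{e:split}. This can be read off from \eqref{e:ids} and from the formulas in the next two steps. For the mixed terms in $|\Theta|^2$, note that $\nabla v-\nabla v^T$ maps $\hat x$ to a multiple of $\mathsf C$ when $h=\mathsf C$. It therefore suffices to check \eqref{e:goal2} on each mode.

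\smallskip\noindent{\bf Step 4.} \emph{Divergence-free modes.}
Let $h=\mathsf C$ have degree $j\ge1$, and let $\lambda=\lambda_j\ge n-1$. Then $Z=0$, and $W=\Delta v$ is a multiple of $\mathsf C$. From $v\cdot x=0$ we get $\partial_kv\cdot\hat x=-v_k/r$. The second identity in \eqref{e:ids}, applied to $\psi=\partial_kv$, gives
\[
\sum_k\big[\operatorname{tr}(\nabla\partial_kv\overline{\nabla\partial_kv})\big]=m(n-1-\lambda-\xi^2).
\]
By \eqref{e:T} and \eqref{e:deg}, $[|\Theta|^2-|W|^2]=m\big(2(\lambda-n+1)-m\xi^2\big)$. Inserting this in \eqref{e:split},
\[
[\Q_q]=-2q_4m(\lambda-n+1)-m\big(\tfrac n2-q_4m\big)\xi^2-(q_3-\tfrac12)[|W|^2]\le0 .
\]

\smallskip\noindent{\bf Step 5.} \emph{The remaining modes.}
If $h$ is a multiple of $\hat x$, then $\Theta=0$, $W=0$, and \eqref{e:deg} is non-positive. So \eqref{e:goal2} holds.

Now let $j\ge1$ and $h=A_-\mathsf H_-+A_+\mathsf H_+$. For a field $v=r^z(a\mathsf P+b\mathsf B)$ one computes
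\begin{align*}
\dv v&=\big((z+n-1)a-\sqrt\lambda\,b\big)r^{z-1}S,\\
\partial_kv_i-\partial_iv_k&=\big((z+1)b-\sqrt\lambda\,a\big)r^{z-1}(\mathsf B_i\hat x_k-\mathsf B_k\hat x_i).
\end{align*}
Set $B_-:=(2-j+\ii\xi)A_-$ and $B_+:=(j+n+\ii\xi)A_+$. For our field, with $z=1+\ii\xi$, the two coefficients above are
\[
\tau:=\mathsf c\,B_-+\mathsf s\,B_+,\qquad\omega:=\mathsf s\,B_--\mathsf c\,B_+ .
\]
Differentiating once more,
\[
Z=\tau\,r^{\ii\xi-1}\big(\ii\xi\,\mathsf P+\sqrt\lambda\,\mathsf B\big),\qquad
W=\omega\,r^{\ii\xi-1}\big(\sqrt\lambda\,\mathsf P+(m+\ii\xi)\mathsf B\big).
\]
The functions $\mathsf B_i\hat x_k-\mathsf B_k\hat x_i$ are multiples of derivatives of $S$ along rotations, so they are spherical harmonics of degree $j$. With $t:=\sqrt\lambda\,\tau$ it follows that
\begin{equation}\label{e:modes}
\begin{gathered}
[|Z|^2]=|t|^2+\xi^2|\tau|^2,\qquad[|W|^2]=(\lambda+m^2+\xi^2)|\omega|^2,\\
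[\langle Z,W\rangle]=m\operatorname{Re}(t\bar\omega),\qquad[|\Theta|^2]=(\lambda+\xi^2)|\omega|^2 .
\end{gathered}
\end{equation}
By \eqref{e:deg}, $[|\nabla^2v|^2-|\Delta v|^2]=mX$, where
\[
X=\big((j-2)(j+m)-(n-1)\xi^2\big)|A_-|^2+\big(j(j+n)-(n-1)\xi^2\big)|A_+|^2 .
\]
The second summand is at most $\frac j{j+n}|B_+|^2$. If $j\ne2$, the first is at most $\frac{j+m}{j-2}|B_-|^2$, with equality for $j=1$. We substitute $B_-=\mathsf c\tau+\mathsf s\omega$ and $B_+=\mathsf s\tau-\mathsf c\omega$, and use $(j-2)(j+n)=\lambda-2n$. This gives
\[
X\le\frac{j+m}{j-2}|B_-|^2+\frac j{j+n}|B_+|^2=|\omega|^2+\frac{|t+n\omega|^2}{\lambda-2n}=G_j(t,\omega).
\]
If $j=2$, the first summand is non-positive and $\lambda=2n$, so
\[
X\le\tfrac2{n+2}|B_+|^2\le\tfrac2{n+2}(|\tau|^2+|\omega|^2)=G_2(t,\omega).
\]
Finally we insert these bounds and \eqref{e:modes} in \eqref{e:split}. The remaining terms containing $\xi^2$ are non-positive, because $q_1>1$ and $q_3>\frac12$. Hence $[\Q_q]\le-F_j(t,\omega)\le0$.
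\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:forms}]
In each case $q$ is found by substituting $Y=Z+W/2$.

For $\Q'$ we have $q=(n,\frac n2,\frac n4,0)$. With $y:=t+\frac m2\omega$,
\[
F_j=(n-1)y^2-my\omega+\tfrac m4(\lambda_j-m)\omega^2-mG_j ,
\]
and in particular
\begin{align*}
(n+1)F_1&=(n^2+n-3)y^2+my\omega+\tfrac m4(n^2+n+1)\omega^2,\\
F_2&=(n-1-\theta)y^2-m(1-\theta)y\omega+\tfrac m4\big(n+2-m\theta-\tfrac8{n+2}\big)\omega^2,\\
(n+3)F_3&=(n^2+n-1)y^2-m(2n+5)y\omega+\tfrac m4(n^2+3n-1)\omega^2,
\end{align*}
where $\theta:=m/(n(n+2))$. The first form is clearly positive definite. Since $0<m\theta<1$, the diagonal coefficients of $F_2$ exceed $m$ and $m/2$, while the mixed one is at most $m$ in modulus. So $F_2$ is positive definite. For $F_3$ we note that, for $n\ge3$,
\[
(n^2+n-1)(n^2+3n-1)-m(2n+5)^2=n^4-11n^2+11n+51>0 .
\]

Let now $n=3$. The forms $F_1,F_2,F_3$ are positive definite if $q_1>\frac76$ and
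\begin{equation}\label{e:three}
\begin{aligned}
(q_1-\tfrac34)(3q_3-q_4-\tfrac34)&>(q_2-\tfrac14)^2,\\
(q_1-\tfrac{16}{15})(7q_3-q_4-\tfrac{22}5)&>(q_2-1)^2,\\
(q_1-\tfrac76)(13q_3-q_4-\tfrac{19}2)&>(q_2-\tfrac32)^2 .
\end{aligned}
\end{equation}
For $\Q''$ set $s:=\frac{19}6(1+\ell)>2$. Then
\[
q=\big(1+\tfrac6{19}(s^2-s),\ \tfrac s2,\ \tfrac{19}{24},\ 0\big),
\]
and $q_1>\frac76$. The second factors in \eqref{e:three} are $\frac{13}8$, $\frac{137}{120}$ and $\frac{19}{24}$. Even if we replace each of them by the smallest, $\frac{19}{24}$, the left-hand sides exceed the right-hand sides, by
\[
\tfrac{13}{96},\qquad\tfrac34s-\tfrac{379}{360},\qquad\tfrac54s-\tfrac{343}{144},
\]
respectively. These numbers are positive for $s>2$.

For $\Q'''$ we have $q=(\frac{33}{13},\frac{17}{13},\frac{68}{91},\frac1{14})$, and \eqref{e:three} reads
\[
\tfrac{93}{52}\cdot\tfrac{517}{364}>\big(\tfrac{55}{52}\big)^2,\qquad
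\tfrac{287}{195}\cdot\tfrac{691}{910}>\big(\tfrac4{13}\big)^2,\qquad
\tfrac{107}{78}\cdot\tfrac17>\big(\tfrac5{26}\big)^2 .
\]
All three inequalities hold.
\end{proof}

\end{document}
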